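\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theoremA}{Theorem}

\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}

\numberwithin{equation}{section}

\newcommand{\mcl}[1]{\mathcal{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\vac}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}

\title{Duality for $C_1$-cofinite vertex tensor categories}
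\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Huang, the $C_1$-cofinite modules for a vertex operator algebra $V$ form a braided monoidal category, but this category need not be closed under submodules or have duals. We prove that if $V$ is simple, self-contragredient, of CFT type, and strongly finitely generated, then contragredients and submodules of $C_1$-cofinite $V$-modules are $C_1$-cofinite. Nothing is assumed about the representation theory or the associated variety of $V$. Together with a recent rigidity theorem of McRae, this shows that the $C_1$-cofinite $V$-modules form a locally finite abelian ribbon category. It also identifies the cocompletion constructed by McRae and Negron with the Ind-completion. The results apply, for example, to all simple principal affine $W$-algebras at non-critical levels. The proof uses determinants of conformal blocks with an irregular singularity of slope less than one.
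\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic problem about a vertex operator algebra $V$ is to find a category of $V$-modules which behaves like the category of finite-dimensional representations of a quantum group. Such a category should be abelian, braided, and rigid. The natural candidate is the category $\mcl{C}_0$ of $C_1$-cofinite modules. Huang \cite{Hu2} proved that $\mcl{C}_0$ is always braided monoidal. McRae and Negron \cite{MN}, improving on \cite{CMY1}, extended this structure to the category $\mcl{C}$ of unions of $C_1$-cofinite modules.

Both \cite{Hu2} and \cite{MN} have to work around the same difficulty: it is not known when the contragredient $M'$ of a $C_1$-cofinite module $M$, or a submodule of $M$, is again $C_1$-cofinite. The question about contragredients is the decisive one. If $\mcl{C}_0$ is closed under contragredients, then it is closed under submodules \cite{McR2}. If in addition $V$ is simple and self-contragredient, then McRae \cite{McR3} has recently shown that $\mcl{C}_0$ is rigid.

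Closure under contragredients has been checked in families where the modules are well understood. These include the Virasoro algebras \cite{CJORY}, many affine vertex operator algebras \cite{CY}, the singlet algebras \cite{CMY3}, and $M(1)^+$ \cite{ALY}. Creutzig, McRae, and Yang \cite{CMY2} conjectured that it holds for all simple self-contragredient quasi-lisse vertex operator algebras of CFT type. In this paper we prove this conjecture with the quasi-lisse condition weakened to strong finite generation.

\subsection{Results for vertex operator algebras}\label{subsec:results}

Except in Example \ref{ex:counter}, we assume throughout that:
\begin{itemize}
\item[(V1)] $V=\bigoplus_{k\geq 0}V_{(k)}$ with $V_{(0)}=\CC\vac$.
\item[(V2)] $V$ is simple, and $V\cong V'$ as a $V$-module.
\item[(V3)] $V$ is strongly generated by finitely many vectors.
\end{itemize}
Our main result is:

\begin{theoremA}[\ref{thm:main}]
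The contragredient of every $C_1$-cofinite $V$-module is $C_1$-cofinite.
\end{theoremA}

This removes the remaining hypothesis from the rigidity theorem of \cite{McR3}, and we get:

\begin{theoremA}[\ref{thm:ribbon}]
The category $\mcl{C}_0$ is closed under submodules, quotients, extensions, and contragredients. It is a locally finite abelian rigid braided ribbon category, with duals given by contragredients.
\end{theoremA}

Both theorems fail without (V2), even for freely generated $V$ (Example \ref{ex:counter}). We do not know whether (V3) can be removed.

\subsection{Applications to cocompletions and \texorpdfstring{$W$}{W}-algebras}

In \cite{MN}, the category $\mcl{C}$ is realized as a localization of $\Ind(\mcl{C}_0)$, because objects of $\mcl{C}_0$ might fail to be compact in $\mcl{C}$. Under our assumptions there is nothing to invert.

\begin{theoremA}[\ref{thm:ind}]
The category $\mcl{C}$ is abelian, its tensor product is exact, and its compact objects are the $C_1$-cofinite modules. The natural functor $\Ind(\mcl{C}_0)\to\mcl{C}$ is a braided monoidal equivalence.
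\end{theoremA}

Conditions (V1)--(V3) can be checked without knowing any $V$-module other than $V$. For instance, they hold for the simple affine $W$-algebra $\mcl{W}_k(\mathfrak{g},f)$ for every simple Lie algebra $\mathfrak{g}$, even nilpotent element $f$, and non-critical level $k$ (Corollary \ref{cor:W}). For comparison, \cite{CDN} treats a semisimple subcategory of $\mcl{C}_0$ for simply-laced $\mathfrak{g}$ and irrational $k$, and notes that little is known at general rational levels.

\subsection{Methods}

We introduce conditions, indexed by a slope $\sigma\in(0,1]$, which interpolate between finite generation and $C_1$-cofiniteness. If the main theorem fails, then there is a worst slope $\sigma<1$ among all contragredients of $C_1$-cofinite modules. A module $M'$ attaining it has non-zero Whittaker coinvariants of slope $\sigma$. These give conformal blocks with an irregular singularity at infinity, like those considered for the Virasoro algebra by Gaiotto \cite{Ga}.

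Individual blocks of this kind are transcendental. However, a connection of rank one has integral slope, so their determinants are elementary functions, as long as the moving points carry $C_1$-cofinite modules. We extend this statement, with a bound on degrees, to a moving point which carries $M'$. To do so, we construct a $C_1$-cofinite module $P$ which absorbs $M'$, and insert two copies of $P$ next to $M'$. Cramer's rule then contradicts the choice of $\sigma$.

Several ingredients come from earlier work. The reductions in Section \ref{sec:tensor} adapt those of Nahm \cite{Na}, Huang \cite{Hu1}, and Miyamoto \cite{Mi}; see also \cite{Ta}. Tensor products are constructed inside a dual space as in \cite{KL,HLZ4}. The construction of $P$ uses the factorial growth argument of Etingof and Penneys \cite{EP}, which is also the basis of \cite{McR3}. The idea of using two copies of $P$ was suggested by the algebraicity of formal functions along positive curves \cite{HM}, although our argument is elementary.

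\subsection{Outline}

In Section \ref{sec:slopes}, we introduce slopes and show that contragredients of $C_1$-cofinite modules are finitely generated. In Section \ref{sec:tensor}, we show that $\mcl{C}_0$ acts on the category of finitely generated modules. These two sections are preparatory.

In Section \ref{sec:absorb}, we construct the module $P$, and in Section \ref{sec:det}, we study the determinants. In Section \ref{sec:main}, we prove the theorems stated above.

\section{Slopes and lengths}\label{sec:slopes}

We fix notation, introduce a scale of cofiniteness conditions, and show that the contragredient of a $C_1$-cofinite module satisfies the weakest of them.

\subsection{Conventions}

Fix a finite set $\mcl{G}$ of homogeneous strong generators of $V$, with weights between $1$ and $K$. A \emph{module} means a grading-restricted generalized $V$-module $L=\bigoplus_{h\in\CC}L_{[h]}$. We write $\overline{L}=\prod_h L_{[h]}$, and the \emph{level} of $l\in L_{[h]}$ is $|l|=\lfloor\re h\rfloor$. For $v\in V_{(k)}$ with $Y(v,x)=\sum_n v_nx^{-n-1}$, we set
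\[
v(n)=v_{k-1-n},
\]
so that $v(n)$ raises weights by $n$. The letter $k$ always denotes the weight of the vector whose modes are being discussed.

Let $C_1(L)$ be the span of all $v_{-1}l$ with $k>0$, and let $d(L)=\dim L/C_1(L)$. Then $\mcl{C}_0$ consists of the modules with $d(L)<\infty$. It is contained in the category $\mcl{F}$ of finitely generated modules. The weights of an object of $\mcl{F}$ lie in finitely many cosets of $\mathbb{Z}$, and the Jordan blocks of $L_0$ on it have bounded size.

\subsection{Cofiniteness at a slope}

\begin{definition}
For rational $\sigma\in(0,1]$, let $L^{\geq\sigma}$ be the span of all $v(n)l$ with $k>0$ and $n\geq\sigma k$. Define $L^{>\sigma}$ in the same way using $n>\sigma k$. We call $L$ \emph{$\sigma$-cofinite} if $\dim L/L^{\geq\sigma}<\infty$.
\end{definition}

The $L_{-1}$-derivative property gives $L^{\geq1}=C_1(L)$.

\begin{lemma}\label{lem:slopes}
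The spaces $L^{\geq\sigma}$ and $L^{>\sigma}$ do not change if we require $v\in\mcl{G}$ in their definitions. Every $\sigma$-cofinite module is finitely generated, and every finitely generated module is $\frac{1}{K}$-cofinite.
\end{lemma}

\begin{proof}
For the first claim we use induction on $k$. We may assume $v=u_{-j}v'$ with $u\in\mcl{G}$ and $j\geq1$. If $v'=\vac$, then $v(n)$ is a multiple of $u(n)$. Otherwise $v(n)l$ is a combination of vectors $u(n_1)v'(n_2)l$ and $v'(n_2)u(n_1)l$ with $n_1+n_2=n$. The weights of $u$ and $v'$ add up to at most $k$, so one of the two modes satisfies the required inequality. We move that mode to the left. The commutator is a combination of modes $v''(n)$ with $v''$ of weight less than $k$, and $\vac(n)=0$ because $n>0$. So the induction hypothesis applies to all terms.

A $\sigma$-cofinite module is generated by a graded complement of $L^{\geq\sigma}$. Conversely, if homogeneous vectors $l_1,\dots,l_s$ generate $L$, then the vectors $v(n)l_i$ span $L$ \cite[Proposition 4.5.6]{LL}. Hence all vectors of large level lie in the span of the spaces $v(n)L$ with $n\geq1$. By the first claim for $\sigma=1/k$, each of these spaces lies in $\sum_{u\in\mcl{G},\,n'\geq1}u(n')L\subseteq L^{\geq1/K}$.
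\end{proof}

Given $\sigma$ and a linear functional $\xi$ on $V$, we define the \emph{Whittaker coinvariants}
\[
\Wh(L)=L\big/\operatorname{span}\{v(n)l-\delta_{n,\sigma k}\,\xi(v)l\mid k>0,\ n\geq\sigma k\},
\]
and we write $[l]$ for the class of $l$. This construction is functorial. If $L$ is $\sigma$-cofinite, then a graded complement of $L^{\geq\sigma}$ spans $\Wh(L)$, so $\Wh(L)$ is finite dimensional.

\begin{lemma}\label{lem:xi}
Suppose $L$ is $\sigma$-cofinite and $\dim L/L^{>\sigma}=\infty$. Then $\xi$ can be chosen so that $[l]\neq0$ for homogeneous vectors $l$ of arbitrarily large level.
\end{lemma}

\begin{proof}
By the commutator formula, the operators $v(\sigma k)$ with $\sigma k\in\mathbb{Z}_{>0}$ preserve $L^{>\sigma}$ and commute on $L/L^{>\sigma}$. By Lemma \ref{lem:slopes}, this quotient is finitely generated over the polynomial ring in those operators with $v\in\mcl{G}$. It is infinite dimensional, so its support contains a non-zero point. The fiber at this point is finite dimensional, so its dual contains a common eigenvector $\mu$ of all the $v(\sigma k)$. Let $\xi$ record the eigenvalues. Choose $u\in\mcl{G}$ whose eigenvalue is non-zero, and a homogeneous $l$ with $\mu(l)\neq0$. Then $\mu(u(\sigma k)^il)\neq0$ for all $i$.
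\end{proof}

\subsection{Finite length}

For $0<q<1$, let $\chi_L(q)=\sum q^{|l|}$, summed over a homogeneous basis of a graded space $L$. Condition (V3) implies $\chi_V(q)<\infty$.

\begin{lemma}\label{lem:lower}
If $L$ is a non-zero module with lowest level $c$, then $\chi_L(q)\geq q^c\chi_V(q)$.
\end{lemma}

\begin{proof}
Let $h_0$ be a weight of $L$ with minimal real part, and choose $l\in L_{[h_0]}$ and $l'\in L'_{[h_0]}$ with $\langle l',l\rangle=1$. List the weights of $\bigoplus_nL_{[h_0+n]}$, with multiplicity, as $h_0+n_i$ with $n_1\leq n_2\leq\cdots$. Let $v^1,v^2,\dots$ be a homogeneous basis of $V$ with weights $k_1\leq k_2\leq\cdots$. Fix an integer $h\geq0$, let $r=\dim V_{\leq h}$, and consider the rational function
\[
\delta(t)=\det\big(t^{k_j}\langle l',Y(v^i,1)Y(v^j,t)l\rangle\big)_{i,j\leq r}.
\]
The $(i,j)$ entry has expansions
\[
\sum_{n\geq0}t^n\langle l',v^i(-n)v^j(n)l\rangle\quad\text{and}\quad\sum_{n\geq0}t^{-n}\langle l',v^j(-n)v^i(n)l\rangle
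\]
at $0$ and $\infty$. By the Cauchy--Binet formula, $\delta$ vanishes at both points to order at least $n_1+\dots+n_r$.

The only pole is at $t=1$, where the $(i,j)$ entry begins with
\[
(1-t)^{-k_i-k_j}\,(\vac,Y(v^i,1)v^j).
\]
Here $(\cdot,\cdot)$ is the invariant form with $(\vac,\vac)=1$. Since
\[
(\vac,Y(u,1)v)=(e^{L_1}(-1)^{L_0}u,e^{L_1}v),
\]
these coefficients form an invertible matrix. So $\delta\neq0$, and its pole has order $2(k_1+\dots+k_r)$. Counting zeros and poles gives $\sum_{i\leq r}n_i\leq\sum_{i\leq r}k_i$. Therefore
\[
\sum_i\max(h-n_i,0)\geq\sum_i\max(h-k_i,0).
\]
Multiplying by $q^h$ and summing over $h$ yields $\sum_iq^{n_i}\geq\sum_iq^{k_i}$.
\end{proof}

\begin{lemma}\label{lem:length}
Every $N$ in $\mcl{C}_0$ has length at most $d(N)$. In particular, $N'$ is finitely generated and $\dim\End(N)\leq d(N)^2$.
\end{lemma}

\begin{proof}
Let $F^pN$ be the span of the vectors $v^1_{-1-n_1}\cdots v^r_{-1-n_r}a$ with $n_i\geq0$ and $\sum n_i\geq p$. By \cite{Li}, the $(-1)$-product makes $\operatorname{gr}V$ a commutative algebra, and $\operatorname{gr}N$ is a $\operatorname{gr}V$-module generated by $N/F^1N$. Hence it is generated by any graded complement $E$ of $C_1(N)$. The filtration is finite on each weight space, so $\chi_N\leq\chi_E\chi_V$.

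If a chain of submodules of $N$ has $s$ non-zero subquotients, with lowest levels $c_1,\dots,c_s$, then Lemma \ref{lem:lower} gives $\sum_iq^{c_i}\leq\chi_E(q)$. Letting $q\to1$ gives $s\leq d(N)$.
\end{proof}

\section{Tensor products with one non-cofinite factor}\label{sec:tensor}

We need to tensor $M'$ with $C_1$-cofinite modules before we know that $M'$ is $C_1$-cofinite. In this section we make $\mcl{F}$ into a module category over $\mcl{C}_0$.

\subsection{Construction}

Let $N$ and $L$ be modules. For $f\in\CC[w^{\pm1},(w-1)^{-1}]$, define an operator on $N\ot L$ by
\[
v[f](a\ot l)=\Res_{w=1}f(w)Y(v,w-1)a\ot l+a\ot\Res_{w=0}f(w)Y(v,w)l.
\]
We write $v(n)$ for $v[w^{k-1-n}]$. These operators satisfy the usual commutator formula. We write the expansion of $f$ at infinity as $\sum_nf_nw^{k-1-n}$.

We use two facts from the theory of Huang, Lepowsky, and Zhang. First, evaluation at $x=1$ identifies intertwining operators of type $\binom{Z}{N\,L}$ with linear maps $I:N\ot L\to\overline{Z}$ such that
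\begin{equation}\label{eq:ward}
I\circ v[f]=\sum_nf_n\,v(n)\circ I
\end{equation}
for all $v$ and $f$ \cite[Proposition 4.8]{HLZ3}. Second, call $\lambda\in(N\ot L)^*$ \emph{compatible} if for each $v$ we have $\lambda\circ v[f]=0$ whenever $f$ vanishes to sufficiently high order at infinity. The compatible functionals form a weak $V$-module, whose opposite vertex operators have modes $\lambda\mapsto\lambda\circ v(n)$ \cite[Section 5.2]{HLZ4}. In particular, $L_0\lambda=\lambda\circ\omega(0)$, where $\omega$ is the conformal vector.

Now fix $\sigma$ and set $\deg(a\ot l)=\sigma|a|+|l|$. For $k>0$ and $n\geq n_0=\lceil\sigma k\rceil$, expanding the residues gives
\begin{align}
a\ot v(n)l&=v(n)(a\ot l)-\sum_{i\geq0}\tbinom{k-1-n}{i}v_ia\ot l,\label{eq:red1}\\
v_{-1}a\ot l&=v\big[\tfrac{w^{k-n_0}}{w-1}\big](a\ot l)-\sum_{i\geq1}\tbinom{k-n_0}{i}v_{i-1}a\ot l+\sum_{n'<n_0}a\ot v(n')l.\label{eq:red2}
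\end{align}
In both identities, every term inside a sum has smaller degree than the left side.

Let $\mathfrak{m}$ be the span of the operators $v(n)$ with $k>0$ and $n\geq\sigma k$. Let $W$ be the space of compatible functionals $\lambda$ such that $\lambda\circ\mathfrak{m}^r=0$ for some $r$.

\begin{proposition}\label{prop:tensor}
Let $N$ be $C_1$-cofinite and let $L$ be $\sigma$-cofinite. Then $W$ is a module. Its contragredient $N\bt L$ represents the functor of intertwining operators of type $\binom{-}{N\,L}$, and
\[
\dim(N\bt L)/(N\bt L)^{\geq\sigma}\leq d(N)\dim L/L^{\geq\sigma}.
\]
\end{proposition}

\begin{proof}
Taking a commutator with an element of $\mathfrak{m}$ lowers the quantity $\sigma k-n$ attached to a mode by at least $\sigma$. So for each mode $v(n)$ there is a $c$ such that its $c$-fold commutators with $\mathfrak{m}$ lie in $\mathfrak{m}+\CC$. Then $\lambda\circ\mathfrak{m}^r=0$ implies $\lambda\circ v(n)\circ\mathfrak{m}^{r+c}=0$. Thus $W$ is a weak submodule.

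Let $W_0$ be the space of compatible functionals killed by all $u(n)$ with $u\in\mcl{G}$ and $n\geq\sigma k$. It is stable under $L_0$. The spaces $C_1(N)$ and $L^{\geq\sigma}$ have finite-dimensional graded complements $E_N$ and $E_L$. The induction in the proof of Lemma \ref{lem:slopes}, applied to opposite vertex operators, shows that elements of $W_0$ are killed by all of $\mathfrak{m}$. By compatibility they kill the first terms on the right of \eqref{eq:red1} and \eqref{eq:red2}. By induction on degree, they are determined by their values on $E_N\ot E_L$. So $\dim W_0\leq\dim E_N\dim E_L$.

Suppose $\lambda\in W$ is killed by $\mathfrak{m}^r$. Only finitely many of the functionals $\lambda\circ u(n)$ with $u\in\mcl{G}$ and $n\geq\sigma k$ are non-zero, and each is killed by $\mathfrak{m}^{r-1}$. By induction on $r$, some non-zero polynomial in $L_0$ sends $\lambda$ into $W_0$. Hence $W=\bigoplus_hW_{[h]}$.

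Every non-zero homogeneous vector of $W$ is carried to a non-zero vector of $W_0$ by operators which lower weights. So the weights of $W$ are bounded below. The map
\[
W_{[h]}\longrightarrow\bigoplus_{u\in\mcl{G},\,n\geq\sigma k}W_{[h-n]}
\]
has kernel contained in $W_0$, so each $W_{[h]}$ is finite dimensional by induction.

Thus $W$ is a module, and the evaluation map $N\ot L\to\overline{W'}$ satisfies \eqref{eq:ward}. If $I:N\ot L\to\overline{Z}$ satisfies \eqref{eq:ward}, then its transpose maps $Z'$ into $W$, because the weights of $Z$ are bounded below. This is the universal property. Finally, $W'/(W')^{\geq\sigma}$ is dual to $W_0$.
\end{proof}

By Lemma \ref{lem:slopes}, we obtain a functor $\bt:\mcl{C}_0\times\mcl{F}\to\mcl{F}$ extending the tensor product of $\mcl{C}_0$. The case $\sigma=1$ gives the known inequality $d(N_1\bt N_2)\leq d(N_1)d(N_2)$.

We denote all the universal intertwining operators by $\Y$. Their coefficients span $N\bt L$, so $\bt$ preserves surjections. If $g$ is a surjection, then the kernel of $1\bt g$ is spanned by the coefficients of $\Y(a,x)l$ with $l\in\ker g$. This follows from the universal property exactly as in \cite[Lemma 7.2]{MN}.

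\subsection{Conformal blocks}

Let $U_r$ be the space of $r$-tuples $(z_1,\dots,z_r)$ of distinct non-zero complex numbers, and let $R_r$ be its ring of regular functions. Fix $N_1,\dots,N_r$ in $\mcl{C}_0$ and $L,Z$ in $\mcl{F}$.

A \emph{block} is a linear map $B$ from $Z'\ot N_1\ot\cdots\ot N_r\ot L$ to multivalued holomorphic functions on $U_r$ with two properties. The action of $L_{-1}$ on $N_i$ corresponds to $\partial_{z_i}$, and the \emph{Ward identities}
\[
B(\zeta\ot v[f]\tau)=\sum_nf_nB\big((\zeta\circ v(n))\ot\tau\big)
\]
hold for $\zeta\in Z'$ and $\tau=a_1\ot\cdots\ot a_r\ot l$. Here $f$ is rational with poles among $0,z_1,\dots,z_r,\infty$, and $v[f]$ is the sum of the residue actions at the finite points.

For $S\subseteq\{1,\dots,r\}$, we consider the boundary divisor along which the $z_i$ with $i\in S$ approach either (I) a common non-zero point or (II) the origin. Let $\epsilon$ be a local equation for it. After the usual blow-ups, these divisors have normal crossings. Their corners correspond to the bracketings of $N_1,\dots,N_r,L$, with the $N_i$ in any order.

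\begin{lemma}\label{lem:ode}
The restriction of a block to $|\zeta|\leq m$ is a solution of a flat connection of finite rank on $U_r$, with regular singularities along these divisors. For large $m$, the following vectors span finitely generated lattices stable under $\epsilon\partial_\epsilon$:
\begin{itemize}
\item[(I)] the vectors $\epsilon^{\sum_j|a_j|}\,\zeta\ot\tau$ with $|\zeta|,|l|\leq m$;
\item[(II)] the vectors $\epsilon^{|l|+\sum_{j\in S}|a_j|}\,\zeta\ot\tau$ with $|\zeta|\leq m$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide $R_r\ot Z'_{\leq m}\ot N_1\ot\cdots\ot N_r\ot L$ by the Ward identities with $f_n=0$ for $n<0$. The operators $\partial_{z_i}+L_{-1}^{(i)}$ define a flat connection on the quotient. We reduce vectors in two ways.
\begin{itemize}
\item[(a)] We remove $v(n)$ from $v(n)l$, for $n\geq1$, using $f=w^{k-1-n}$. This lowers $|l|$.
\item[(b)] We remove $v_{-1}$ from $v_{-1}a_i$, for $k>0$, using $f=(w/z_i)^{k-1}/(w-z_i)$. This lowers $\sum_j|a_j|$ and does not raise $|l|$.
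\end{itemize}
Since the $N_i$ are $C_1$-cofinite and $L$ is $\frac1K$-cofinite, lexicographic induction shows that the quotient is finitely generated over $R_r$.

Both lattices are stable under $\epsilon\partial_\epsilon$, because this vector field involves only the operators $L_{-1}^{(i)}$ with $i\in S$, with coefficients $O(\epsilon)$. To see that the lattices are finitely generated, we check that the reductions stay inside them.

In case (I), only (b) is needed. The coefficient of $v_qa_j$ is $O(\epsilon^{-1-q})$ for $q\geq0$, and the coefficients at $0$ and $\infty$ are $O(1)$.

In case (II), consider first (a), and (b) with $i\in S$. The terms at $0$ and at $z_j$ with $j\in S$ have the required order by homogeneity of $f$. In the other terms, the exponent of $\epsilon$ drops by $n$ in (a) and by $k$ in (b), while the coefficients are $O(1)$ and $O(\epsilon^{1-k})$, respectively. For (b) with $i\notin S$, the coefficient of $v_qa_j$ with $j\in S$ is $O(\epsilon^{k-1-q})$, and all other coefficients are $O(1)$.
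\end{proof}

We use the standard consequences of regularity \cite{De}. Blocks have convergent expansions along boundary strata in complex powers of the local equations and in their logarithms. The exponents are bounded below on each finitely generated lattice. Conversely, formal solutions of this shape at a corner converge. So every composite of intertwining operators among objects of $\mcl{F}$, taken according to a bracketing of $N_1,\dots,N_r,L$, is the expansion of a block.

\subsection{Associativity}

\begin{proposition}\label{prop:assoc}
For $r=2$, every block has expansions
\[
\langle\zeta,g\,\Y(a_1,z_1)\Y(a_2,z_2)l\rangle\quad\text{and}\quad\langle\zeta,g'\,\Y(\Y(a_1,z_1-z_2)a_2,z_2)l\rangle
\]
for unique homomorphisms $g$ and $g'$ into $Z$. The resulting isomorphisms $N_1\bt(N_2\bt L)\cong(N_1\bt N_2)\bt L$ make $\mcl{F}$ a $\mcl{C}_0$-module category. For every $r$, analytic continuation between adjacent corners is given by these isomorphisms and by the associativity and braiding of $\mcl{C}_0$.
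\end{proposition}

\begin{proof}
We treat both expansions together. For the first, set $z_1=1$, $x=z_2$, $w_0=0$, and take $\tau\in N_2\ot L$. For the second, set $z_2=1$, $x=z_1-z_2$, $w_0=1$, and take $\tau\in N_1\ot N_2$. Let $o$ be the tensor product of the two remaining vectors, and expand
\[
B\big(o\ot(x^{L_0}\ot x^{L_0})\tau\big)=\sum_{h,j}\lambda^o_{h,j}(\tau)\,x^h(\log x)^j.
\]
The derivative property and the Ward identities give
\begin{equation}\label{eq:coeff}
\lambda^o_{h,j}\circ\omega(0)=h\lambda^o_{h,j}+(j+1)\lambda^o_{h,j+1},\qquad
\lambda^o_{h,j}\circ v[f]=\sum_nf_n\,\lambda^{o\cdot v(n)}_{h-n,j}.
\end{equation}
Here $o\cdot v(n)$ is the negative of the sum of the residue actions of $v$ and $(w-w_0)^{k-1-n}$ at the two remaining points.

In the first case, Lemma \ref{lem:ode} bounds $\re h$ from below when $|\zeta|\leq m$. This condition on $o$ is preserved by the operators $v(n)$ with $n>0$.

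In the second case, we claim that $\re h$ is bounded below independently of $o$. Among the exponents occurring for $|\zeta|,|l|\leq m$, choose $h$ with minimal real part. Reduction (b) shows that, for $k>0$, the operators $v[1/w]$ and $v[1/(w-1)]$ on $\tau$ map the lattice (I) into $x$ times itself. So they kill $\lambda^o_{h,j}$. By \eqref{eq:red1} and \eqref{eq:red2} with $\sigma=1$, the functionals with this property form a finite-dimensional space which does not depend on $m$. This space contains generalized $\omega(0)$-eigenvectors for only finitely many eigenvalues. The claim follows.

In both cases, \eqref{eq:coeff} now shows that $\lambda^o_{h,j}$ is compatible and is killed by all sufficiently long products of weight-raising modes. Let $T$ be $N_2\bt L$ or $N_1\bt N_2$, respectively. Proposition \ref{prop:tensor} gives $\lambda^o_{h,j}\in T'_{[h]}$. So $\mu^o=\sum_h\lambda^o_{h,0}$ is a functional on $T$, and by the first equation in \eqref{eq:coeff}, the expansion of $B$ is $\mu^o\circ\Y$. The Ward identities for functions with poles at $0,1,\infty$ say that $o\mapsto\mu^o$ satisfies \eqref{eq:ward}. The universal property now gives $g$ and $g'$.

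Thus both triple products represent the functor of blocks. Comparing the expansions on $z_1>z_2>0$ gives the associativity isomorphism. For $L$ in $\mcl{C}_0$ it is the one in \cite{Hu2}, which is characterized by the same comparison.

For general $r$, two adjacent corners are joined by a boundary stratum. Expand a composite of intertwining operators transversally to this stratum. Each coefficient is a finite combination of blocks with $r=2$, so it continues along the stratum by the corresponding associativity or braiding isomorphism. In particular, both sides of the pentagon describe continuation inside the simply connected region $z_1>z_2>z_3>0$. They agree because the coefficients of a composite of universal intertwining operators span its target. The unit constraint is given by the vertex operator, as in $\mcl{C}_0$.
\end{proof}

From now on we suppress associativity and unit isomorphisms. We write $\mcl{R}$ for the braiding and $\theta=e^{2\pi iL_0}$ for the twist.

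\section{Absorbing a contragredient}\label{sec:absorb}

Let $M$ be a non-zero object of $\mcl{C}_0$, so that $M'$ is in $\mcl{F}$. We construct a $C_1$-cofinite module $P$ such that the quotient of $P\bt M'$ detected by pairing with $M$ is $C_1$-cofinite. The model is the polynomial representation $\det$ of $GL_n$, whose product with the dual of the standard representation is polynomial.

Skew-symmetry and adjunction \cite{FHL,HLZ2} give a bijection $\mcl{X}\mapsto\mcl{X}^\dagger$ from intertwining operators of type $\binom{L'}{M\,T}$ to those of type $\binom{M'}{T\,L}$, with
\begin{equation}\label{eq:dagger}
\langle\mcl{X}(m,y)t,l\rangle=\big\langle(e^{\pi i}y^{-2})^{L_0}m,\ \mcl{X}^\dagger(e^{L_1/y}t,y)\,(e^{-\pi i}y^2)^{L_0}e^{yL_1}l\big\rangle.
\end{equation}
Using $V\cong V'$, define $\ev:M\bt M'\to V$ by
\[
(\ev\circ\Y)^\dagger(b,y)v=e^{yL_{-1}}Y(v,-y)b.
\]
It is non-zero, hence surjective, and $\ev(1\bt\theta_{M'})=\ev(\theta_M\bt1)$. For $N$ in $\mcl{C}_0$, set
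\[
\varepsilon_N=(1_N\bt\ev)(\mcl{R}_{M,N}\bt1):M\bt N\bt M'\longrightarrow N.
\]
This is natural in $N$.

\begin{proposition}\label{prop:absorb}
There are objects $P\neq0$ and $Q$ of $\mcl{C}_0$ and a surjection $\pi:P\bt M'\to Q$ such that:
\begin{enumerate}
\item $\varepsilon_P$ factors through $1_M\bt\pi$.
\item $\ker\pi$ is stable under $\theta_P\bt\theta_{M'}$.
\item $\ker(1_P\bt\pi)\subseteq P\bt P\bt M'$ is stable under $\mcl{R}_{P,P}\bt1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $M^n=M^{\bt n}$. For $1\leq j\leq n$, let
\[
\beta_j=1_{M^{j-1}}\bt\mcl{R}_{M,M^{n-j}},\qquad e_j=(1_{M^{n-1}}\bt\ev)(\beta_j\bt1).
\]
Thus $e_j$ pairs $M'$ with the $j$th factor of $M^n$. Let
\[
\eta_n=(e_1,\dots,e_n):M^n\bt M'\longrightarrow(M^{n-1})^{\oplus n}.
\]
If $\eta_n$ is surjective, then the map
\[
\End(M^{n-1})^{\oplus n}\longrightarrow\End(M^n),\qquad(\phi_j)\longmapsto\sum_j(\phi_j\bt1_M)\beta_j
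\]
is injective. Indeed, tensoring a relation with $M'$ and applying $1\bt\ev$ gives $\sum_j\phi_je_j=0$. So if every $\eta_n$ were surjective, we would have $\dim\End(M^n)\geq n!$ for all $n$. This is impossible, because Lemma \ref{lem:length} gives $\dim\End(M^n)\leq d(M)^{2n}$.

Since $\eta_1=\ev$ is surjective, we can choose $n$ such that $\eta_n$ is surjective and $\eta_{n+1}=(\varepsilon_{M^n},1_M\bt\eta_n)$ is not. Let $P$ be the cokernel of $\eta_{n+1}$. It is non-zero and $C_1$-cofinite. Writing the quotient map as $(\phi,-\psi)$ with $\phi:M^n\to P$, we have
\begin{equation}\label{eq:relation}
\varepsilon_P(1_M\bt\phi\bt1)=\phi\,\varepsilon_{M^n}=\psi\,(1_M\bt\eta_n).
\end{equation}
Because $1_M\bt\eta_n$ is surjective, the image of $\psi$ lies in the image of $\phi$. So $\phi$ is surjective.

Let $\pi:P\bt M'\to Q$ be the quotient by the submodule of all $t$ such that $\varepsilon_P\Y(m,x)t=0$ for every $m\in M$. Then (1) holds. Property (2) follows from
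\[
\varepsilon_P(1\bt\theta_P\bt\theta_{M'})=\theta_P\,\varepsilon_P(\theta_M\bt1\bt1).
\]
By \eqref{eq:relation}, the map $\phi\bt1$ sends $\ker\eta_n$ into $\ker\pi$. Since $\eta_n$ is surjective, there are maps $\psi_j:M^{n-1}\to Q$ with
\[
\pi(\phi\bt1)=\sum_j\psi_je_j.
\]
So $Q$ is a quotient of $(M^{n-1})^{\oplus n}$, and is therefore $C_1$-cofinite.

For (3), naturality of the braiding and the hexagon identity give
\begin{align*}
&(1_P\bt\pi)(\mcl{R}_{P,P}\bt1)(\phi\bt1_P\bt1)\\
&\qquad=\sum_j(1_P\bt\psi_je_j)(\mcl{R}_{M^n,P}\bt1)\\
&\qquad=\sum_j(1_P\bt\psi_j)\,\mcl{R}_{M^{n-1},P}\,(1_{M^{n-1}}\bt\varepsilon_P)(\beta_j\bt1_P\bt1).
\end{align*}
By (1), this map factors through $1_{M^n}\bt\pi$. Since $\phi$ is surjective, $(1_P\bt\pi)(\mcl{R}_{P,P}\bt1)$ kills the coefficients of $\Y(p,x)t$ for all $p\in P$ and $t\in\ker\pi$. These coefficients span $\ker(1_P\bt\pi)$.
\end{proof}

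\section{Determinants of Whittaker blocks}\label{sec:det}

In this section we fix a rational number $\sigma\in(0,1)$ and a functional $\xi$. We show that determinants of blocks with values in Whittaker coinvariants are elementary functions. We treat one and two $C_1$-cofinite insertions first, and then an insertion of $M'$.

We apply $[\,\cdot\,]$ to formal series coefficient by coefficient. Determinants are taken in a fixed basis of the relevant space of coinvariants, and the index $i$ runs over as many columns as its dimension.

Suppose $f$ is a rational function times complex powers of linear forms. We write $\deg_zf$ for the real part of its leading exponent as $z\to\infty$ with the other variables fixed. Orders along divisors are also measured by real parts. The letter $c$ denotes constants, which may change from line to line.

\subsection{One insertion}

\begin{lemma}\label{lem:one}
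Let $N$ be $C_1$-cofinite and let $L$ be $\sigma$-cofinite. There are $\gamma\in\CC$ and $c$ such that, for all homogeneous $a_i\in N$ and $l_i\in L$, the determinant
\[
\Delta=\det\big([\Y(a_i,z)l_i]\big)
\]
in $\Wh(N\bt L)$ lies in $z^\gamma\CC[z^{\pm1}]$ and satisfies $\deg_z\Delta\leq c-(1-\sigma)\sum_i|a_i|$.
\end{lemma}

\begin{proof}
Let $T=N\bt L$ and $\mcl{N}=\sum_{h\in\CC}z^h\CC[[z]][\log z]$. Define a linear map $\tau\mapsto\{\tau\}$ from $N\ot L$ to $\Wh(T)\ot\mcl{N}$ by
\[
\{a\ot l\}=[z^{L_0}\Y(a,1)l]=[\Y(z^{L_0}a,z)z^{L_0}l].
\]
Equation \eqref{eq:ward} gives
\begin{equation}\label{eq:brace}
z\partial_z\{\tau\}=\{\omega(0)\tau\},\qquad\{v[f]\tau\}=f_{\sigma k}\,\xi(v)z^{\sigma k}\{\tau\}.
\end{equation}
The second identity holds when $k>0$ and $f_n=0$ for $n<\sigma k$. We interpret $f_{\sigma k}$ as $0$ if $\sigma k\notin\mathbb{Z}$.

Let $H$ be the $\CC[z]$-span of all $\{\tau\}$. By \eqref{eq:red1}, \eqref{eq:red2}, and \eqref{eq:brace}, it is finitely generated. It is torsion free, so it has a basis $g_1,\dots,g_r$. The same identities show, by induction on degree, that
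\begin{equation}\label{eq:degree}
\text{the coordinates of $\{\tau\}$ in this basis have degree at most $\deg\tau+c$.}
\end{equation}
Also, $H$ is stable under $z\partial_z$, so it defines a system with a regular singularity at $0$. Its solutions are the $\CC[z]$-linear maps $\varphi:H\to\mcl{N}$ commuting with $z\partial_z$. They form a vector space of dimension $r$.

We claim that this space is $\Wh(T)^*$. Each functional on $\Wh(T)$ gives a solution, and distinct functionals give distinct solutions because the coefficients of $\Y$ span $T$. Conversely, given a solution $\varphi$, write
\[
\varphi\{\tau\}=\sum_{h,j}\lambda_{h,j}(\tau)z^h(\log z)^j.
\]
The exponents are bounded below since $H$ is finitely generated. The second identity in \eqref{eq:brace} shows that each $\lambda_{h,j}$ is compatible and is killed by a power of $\mathfrak{m}$. By Proposition \ref{prop:tensor} and the first identity, $\lambda_{h,j}\in T'_{[h]}$. So $\sum_h\lambda_{h,0}$ is a functional on $T$. By \eqref{eq:brace}, it descends to $\Wh(T)$ and induces $\varphi$. This proves the claim.

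Therefore $r=\dim\Wh(T)$, and $\Delta_0=\det(g_1,\dots,g_r)$ is the Wronskian of the system. In particular, $\Delta_0\neq0$ and $(z\partial_z)^j\Delta_0=A_j\Delta_0$ for polynomials $A_j$. The operator
\[
\omega(0)=(L_0+L_{-1})\ot1+1\ot L_0
\]
raises degrees by at most $\sigma$. So \eqref{eq:degree} and the Leibniz rule give $\deg A_j\leq\sigma j+c$. If $A_1$ were not constant, we would have $\deg A_j=j\deg A_1\geq j$. Since $\sigma<1$, the polynomial $A_1$ is constant, and $\Delta_0$ is a multiple of a power of $z$.

By \eqref{eq:degree}, $\det(\{a_i\ot l_i\})$ is $\Delta_0$ times a polynomial of degree at most $c+\sum_i(\sigma|a_i|+|l_i|)$. Finally, the difference between $L_0$ and the level is a module endomorphism of both $N$ and $L$. The sum of these two endomorphisms induces an operator $\nu$ on $\Wh(T)$, and
\[
\{a\ot l\}=z^{|a|+|l|}z^\nu[\Y(a,z)l].
\]
Taking determinants proves the lemma.
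\end{proof}

It is essential below that the bound in Lemma \ref{lem:one} does not depend on the $l_i$.

\subsection{Two insertions}

\begin{lemma}\label{lem:two}
Let $N_1,N_2$ be $C_1$-cofinite and let $L$ be $\sigma$-cofinite. There are $\gamma_1,\gamma_2,\gamma_{12}\in\CC$ and $c$ such that, for all homogeneous vectors, the determinant
\[
\Delta=\det\big([\Y(a_{1,i},z_1)\Y(a_{2,i},z_2)l_i]\big)
\]
in $\Wh(N_1\bt N_2\bt L)$ is the expansion of an element of $z_1^{\gamma_1}z_2^{\gamma_2}(z_1-z_2)^{\gamma_{12}}R_2$. Moreover, for $s=1,2$,
\[
\deg_{z_s}\Delta\leq c-(1-\sigma)\sum_i|a_{s,i}|,\qquad\ord_{z_s=0}\Delta\geq-c-\sum_i(|a_{s,i}|+|l_i|).
\]
\end{lemma}

\begin{proof}
Decompose $\Delta$ by total degree in $(z_1,z_2)$. The degrees are bounded below and lie in finitely many cosets of $\mathbb{Z}$. Each component is a finite sum of products of blocks.

By Proposition \ref{prop:assoc}, a loop in $U_2$ acts on all columns through one automorphism of $N_1\bt N_2\bt L$. So it multiplies $\Delta$ by a scalar which is independent of the vectors. Choose $\gamma_1,\gamma_2,\gamma_{12}$ to match this character of $\pi_1(U_2)$. Since blocks have moderate growth, every component has the stated form.

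Each coefficient of the expansion of $\Delta$ in $z_2$ is a finite sum of determinants as in Lemma \ref{lem:one}, for the pair $(N_1,N_2\bt L)$. This gives the bound on $\deg_{z_1}$ for every component. The bound on $\ord_{z_2=0}$ holds because the weights of $N_2\bt L$ are bounded below. Exchanging the two points by the braiding gives the other two bounds.

In the same way, the expansion through $N_1\bt N_2$ bounds $\ord_{z_1=z_2}$ from below, uniformly over the components. The total degree of a non-zero component is at most
\[
\deg_{z_1}+\deg_{z_2}-\ord_{z_1=z_2}.
\]
So only finitely many components are non-zero.
\end{proof}

\subsection{Inserting the contragredient}\label{subsec:three}

Let $M$, $P$, $Q$, and $\pi$ be as in Proposition \ref{prop:absorb}. Let $T=P\bt Q$, and let $L$ be $\sigma$-cofinite. We place $M'$ at $y$ and two copies of $P$ at $z_1=y+x_1$ and $z_2=y+x_2$. For a tensor $\tau=p_1\ot p_2\ot b\ot l$ of homogeneous vectors in $P\ot P\ot M'\ot L$, set
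\[
F(\tau)=\big[\Y\big(\Y(p_1,x_1)\,\pi\Y(p_2,x_2)b,\ y\big)l\big].
\]
This is a formal series in $y$, $x_1/y$, and $x_2/x_1$ with coefficients in $\Wh(T\bt L)$. We do not claim that it converges. We regard $R_3$ as a ring of functions of $(z_1,z_2,y)$, and $\deg_y$ is taken with $z_1$ and $z_2$ fixed.

Our main result for the section is the following.

\begin{proposition}\label{prop:three}
There is a product $\Lambda$ of complex powers of $z_1$, $z_2$, $y$, and their differences such that every determinant $D=\det(F(\tau_i))$ is the expansion of an element of $\Lambda R_3$. If all vectors are fixed except the vector $b\in M'$ in one column, then
\[
\deg_yD\leq c-(1-\sigma)|b|,
\]
with $c$ independent of $b$.
\end{proposition}

\begin{proof}
Let $j=|b|$. All constants below are independent of $b$. The classes modulo $\mathbb{Z}$ of the exponents $\alpha_1,\alpha_2,\beta,\gamma,\kappa$ are independent of all the vectors.

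\emph{Step 1: the expansion near $z_1=z_2=y$.} The monodromy of the block $\Y(p_1,x_1)\Y(p_2,x_2)b$, including the exchange of $x_1$ and $x_2$, is generated by two automorphisms of $P\bt P\bt M'$:
\[
\mcl{R}_{P,P}\bt1\qquad\text{and}\qquad1_P\bt\big(\theta_{P\bt M'}(\theta_P\bt\theta_{M'})^{-1}\big).
\]
Both preserve $\ker(1_P\bt\pi)$, by Proposition \ref{prop:absorb} and the finite dimensionality of weight spaces. So they induce automorphisms of $T$, and hence of $\Wh(T\bt L)$. It follows that loops in $(x_1,x_2)$ multiply $D$ by scalars. It also follows that exchanging $x_1$ and $x_2$ turns $D$ into a non-zero multiple of the determinant with $p_1$ and $p_2$ interchanged in every column.

Each component of $D$ of fixed total degree in $(x_1,x_2)$ is a finite sum of products of blocks in $(x_1,x_2)$, multiplied by determinants as in Lemma \ref{lem:one} for $(T,L)$. The weights of $Q$ are bounded below, so each component has order at least $-j-c$ along $x_2=0$. By symmetry the same holds along $x_1=0$. The weights of $P\bt P$ are bounded below, so each component has order at least $-c$ along $x_1=x_2$. Therefore
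\begin{equation}\label{eq:step1}
D\in x_1^{\alpha_1-j}x_2^{\alpha_2-j}(x_1-x_2)^\beta y^\gamma\,\CC[y^{\pm1}][[x_1,x_2]].
\end{equation}

\emph{Step 2: the expansion along $z_2=y$.} Write $D=\sum_sx_2^sD_s$. By Proposition \ref{prop:assoc}, each $D_s$ is a finite sum of determinants as in Lemma \ref{lem:two}, for the modules $(P,Q,L)$ at the points $(z_1,y)$, expanded in $x_1/y$. In these determinants the vectors from $P$ and $L$ are fixed. The vectors $q_i\in Q$ satisfy $\sum_i|q_i|\geq\re s+j-c$.

By Lemma \ref{lem:two}, there are $\kappa\in\CC$ and $c$, independent of $s$ and $b$, such that $z_1^{-\kappa}D_s$ is holomorphic at $z_1=0$ and
\begin{equation}\label{eq:step2}
\deg_{z_1}D_s\leq c,\qquad\deg_yD_s\leq c-(1-\sigma)(\re s+j).
\end{equation}
Thus $z_1^{-\kappa}D_s$ is a polynomial in $z_1=x_1+y$ and $y$, times powers of $x_1$ and $y$. By the first bound, it is a finite sum of monomials $x_1^ty^{t'}$ with $\re t\leq c$. After lowering $\kappa$ by an integer, the same holds with $p_1$ and $p_2$ interchanged.

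\emph{Step 3: the series terminates.} Let
\[
\widetilde{D}=z_1^{-\kappa}z_2^{-\kappa}(x_1-x_2)^{-\beta}D=\sum_sx_2^s\widetilde{D}_s,
\]
with $z_1^{-\kappa}$ and $z_2^{-\kappa}$ expanded in $x_1/y$ and $x_2/y$. By \eqref{eq:step1}, $\widetilde{D}$ is a monomial times an element of $\CC[y^{\pm1}][[x_1,x_2]]$. So it is the same series whether we expand first in $x_2$ or first in $x_1$.

Expanding $z_2^{-\kappa}(x_1-x_2)^{-\beta}$ in $x_2$ shows that $\widetilde{D}_s$ is a finite linear combination of the terms
\begin{equation}\label{eq:terms}
y^{-\kappa-m}\,x_1^{-\beta-m'}\,z_1^{-\kappa}D_{s-m-m'},\qquad m,m'\geq0.
\end{equation}
By Step 2, all exponents of $x_1$ in $\widetilde{D}$ have real part at most $c$. By symmetry, the same holds for $x_2$. Hence $\widetilde{D}$ is a finite sum of monomials. This proves the first assertion.

Finally, \eqref{eq:step2} and \eqref{eq:terms} give $\deg_y\widetilde{D}_s\leq c-(1-\sigma)(\re s+j)$. Since $x_2=z_2-y$, we get
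\[
\deg_y(x_2^s\widetilde{D}_s)\leq c+\sigma\re s-(1-\sigma)j.
\]
Only exponents with $\re s\leq c$ occur, so the degree bound follows.
\end{proof}

\section{Main results for vertex operator algebras}\label{sec:main}

We now prove the theorems stated in the introduction, for $V$ satisfying (V1)--(V3).

\subsection{Contragredients}

\begin{theorem}\label{thm:main}
The contragredient of every $C_1$-cofinite $V$-module is $C_1$-cofinite.
\end{theorem}

\begin{proof}
\emph{Step 1: the worst slope.} Let $\Sigma$ be the finite set of fractions in $(0,1]$ with denominator at most $K$. By Lemmas \ref{lem:slopes} and \ref{lem:length}, $N'$ is $\frac1K$-cofinite for every $N$ in $\mcl{C}_0$. Let $\sigma$ be the largest element of $\Sigma$ such that every such $N'$ is $\sigma$-cofinite. We must show that $\sigma=1$.

Suppose $\sigma<1$, and let $\sigma^+$ be the next element of $\Sigma$. Lemma \ref{lem:slopes} gives $L^{>\sigma}=L^{\geq\sigma^+}$ for all $L$. So there is an $M$ in $\mcl{C}_0$ with $\dim M'/(M')^{>\sigma}=\infty$. Choose $\xi$ for $M'$ by Lemma \ref{lem:xi}, and choose $P$, $Q$, and $\pi$ by Proposition \ref{prop:absorb}. Let $T=P\bt Q$ and
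\[
L=(P\bt P)'.
\]
By the choice of $\sigma$, the module $L$ is $\sigma$-cofinite. So Section \ref{subsec:three} applies.

\emph{Step 2: a block with two expansions.} By the hexagon identity,
\[
\varepsilon_{P\bt P}=(1_P\bt\varepsilon_P)(\mcl{R}_{M,P}\bt1\bt1).
\]
By Proposition \ref{prop:absorb}(1), this map factors through $M\bt T$. Let $\mcl{X}$ be the corresponding intertwining operator of type $\binom{P\bt P}{M\,T}$. By Proposition \ref{prop:assoc} and the definition of $\varepsilon_{P\bt P}$, the block
\[
\langle\mcl{X}(m,y)\Y(p_1,w_1)\,\pi\Y(p_2,w_2)b,\ l\rangle
\]
continues analytically to
\[
\langle\Y(\Y(p_1,w_1-w_2)p_2,w_2)\,\ev\Y(m,y)b,\ l\rangle.
\]
All three moving points here carry $C_1$-cofinite modules.

Now apply the M\"obius transformation $w\mapsto y^2/(y-w)$. It sends $y,0,\infty$ to $\infty,y,0$. Let $z_i$ be the image of $w_i$. By the $L_{-1}$-, $L_0$-, and $L_1$-conjugation formulas \cite{FHL,HLZ2}, it carries each composite to a composite along the same trivalent tree, now rooted at $m$. The inserted vectors change by exponentials of $L_0$ and $L_1$, and the operator adjacent to $m$ changes by \eqref{eq:dagger}.

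We thus obtain, for $\tau=p_1\ot p_2\ot b\ot l$, an $\overline{M'}$-valued function $G(\tau)$ whose components are multivalued and holomorphic in $(z_1,z_2,y)\in U_3$. It has the two expansions
\begin{gather}
\mcl{X}^\dagger\big(\Y(p_1,x_1)\,\pi\Y(p_2,x_2)b,\ y\big)l,\label{eq:G1}\\
e^{yL_{-1}}Y(\Omega,-y)b,\qquad\text{where }\Omega=\mcl{E}(\Y(p_1,z_1-z_2)p_2,z_2)l.\label{eq:G2}
\end{gather}
Here $\mcl{E}$ is the non-zero intertwining operator of type $\binom{V}{P\bt P\ L}$ obtained from the unit isomorphism of $P\bt P$.

Since $V$ is simple, the coefficients of $\mcl{E}$ span $V$. So we can fix homogeneous $p_1$, $p_2$, and $l$ such that the coefficient $\Omega_0(z_1,z_2)$ of $\vac$ in $\Omega$ is non-zero.

\emph{Step 3: Cramer's rule.} Let $\mathbb{K}$ be the field of fractions of the ring of logarithmic series containing the coordinates of the $F(\tau)$. Its field of constants is $\CC$. By the $L_{-1}$-derivative property, the $\mathbb{K}$-span of all $F(\tau)$ is stable under partial derivatives. So its reduced echelon basis has constant entries. The coefficients of the $F(\tau)$ span $\Wh(T\bt L)$, so this span is all of $\mathbb{K}\ot\Wh(T\bt L)$. Hence we can fix tensors $\tau_i$ with $D_0=\det(F(\tau_i))\neq0$.

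Let $\tau=p_1\ot p_2\ot b\ot l$, with $p_1,p_2,l$ as in Step 2. Cramer's rule gives
\[
D_0F(\tau)=\sum_iD_iF(\tau_i),
\]
where $D_i$ is the determinant with $\tau$ in place of $\tau_i$. By Proposition \ref{prop:three}, all these determinants lie in $\Lambda R_3$, and $\deg_yD_i\leq c-(1-\sigma)|b|$ for $i\geq1$. By Lemma \ref{lem:xi}, we can choose $b$ such that $[b]\neq0$ and $\deg_yD_i<\deg_yD_0$ for all $i\geq1$.

Divide by $\Lambda$, clear denominators, and apply the map $\Wh(T\bt L)\to\Wh(M')$ induced by $\mcl{X}^\dagger$. We obtain
\begin{equation}\label{eq:cramer}
A_0[G(\tau)]=\sum_iA_i[G(\tau_i)],
\end{equation}
where $A_i\in\CC[z_1,z_2,y]$, $A_0\neq0$, and $\deg_yA_i<\deg_yA_0$ for $i\geq1$. At this stage $G$ is expanded as in \eqref{eq:G1}.

\emph{Step 4: the contradiction.} In each total degree, \eqref{eq:cramer} is an identity among finitely many holomorphic functions. So it persists under analytic continuation, and it also holds for the expansion \eqref{eq:G2}.

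The commutator $[L_{-1},v(n)]$ is a multiple of $v(n+1)$, so $L_{-1}$ acts on $\Wh(M')$. We may therefore cancel the formal power series $e^{yL_{-1}}$ from \eqref{eq:cramer}. For $v\in V_{(k)}$ with $k>0$, the expression
\[
[Y(v,-y)b]=\sum_{n\leq\sigma k}(-y)^{n-k}[v(n)b]
\]
contains only negative powers of $y$, because $\sigma<1$. Therefore
\[
e^{-yL_{-1}}[G(\tau)]=\Omega_0[b]+O(y^{-1}).
\]
For the same reason, no $e^{-yL_{-1}}[G(\tau_i)]$ contains a positive power of $y$.

Compare the coefficients of $y^{\deg_yA_0}$ in \eqref{eq:cramer}. On the right we get zero. On the left we get the leading coefficient of $A_0$ times $\Omega_0[b]$, which is non-zero. This contradiction shows that $\sigma=1$.
\end{proof}

\subsection{Ribbon structure and the cocompletion}

We use the following theorem of McRae \cite[Section 1.2]{McR3}. If a vertex operator algebra is simple and self-contragredient, and its category of $C_1$-cofinite modules is closed under contragredients, then this category is a locally finite abelian braided ribbon category, with duals given by contragredients.

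\begin{theorem}\label{thm:ribbon}
The category $\mcl{C}_0$ is closed under submodules, quotients, extensions, and contragredients. It is a locally finite abelian rigid braided ribbon category, with duals given by contragredients.
\end{theorem}

\begin{proof}
The functor $L\mapsto L/C_1(L)$ is right exact, which gives closure under quotients and extensions. Let $N$ be a submodule of an object $M$ of $\mcl{C}_0$. Then $N'$ is a quotient of $M'$, so it is $C_1$-cofinite by Theorem \ref{thm:main}. Applying that theorem again, $N\cong N''$ is $C_1$-cofinite. The remaining assertions follow from Theorem \ref{thm:main} and McRae's theorem.
\end{proof}

Recall that $\mcl{C}$ is the category of generalized $V$-modules which are unions of $C_1$-cofinite submodules. By \cite[Theorems 5.7 and 6.10]{MN}, it is cocomplete and braided monoidal, its tensor product is cocontinuous in each factor, and the colimit functor $\Ind(\mcl{C}_0)\to\mcl{C}$ is braided monoidal.

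\begin{theorem}\label{thm:ind}
The category $\mcl{C}$ is abelian, its tensor product is exact, and its compact objects are the $C_1$-cofinite modules. The natural functor $\Ind(\mcl{C}_0)\to\mcl{C}$ is a braided monoidal equivalence.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:ribbon}, $\mcl{C}$ is closed under submodules as well as quotients and direct sums. So it is abelian.

Let $N$ be in $\mcl{C}_0$, and let $X=\varinjlim X_\alpha$ be a filtered colimit in $\mcl{C}$. The map
\[
\varinjlim\Hom(N,X_\alpha)\longrightarrow\Hom(N,X)
\]
is injective because $N$ is finitely generated. For surjectivity, the image of any map $N\to X$ lies in the image of a $C_1$-cofinite submodule $N_1$ of some $X_\alpha$. The kernel of $N_1\to X$ is finitely generated, so it maps to zero in some later $X_\beta$. The given map then lifts to $X_\beta$. Thus $N$ is compact. Conversely, the identity of a compact object factors through one of its $C_1$-cofinite submodules.

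Compactness shows that $\Ind(\mcl{C}_0)\to\mcl{C}$ is fully faithful, and it is essentially surjective by definition. Tensoring with an object of $\mcl{C}_0$ is exact on $\mcl{C}$ by rigidity. Exactness for arbitrary objects follows from cocontinuity and the exactness of filtered colimits.
\end{proof}

\subsection{Examples}

\begin{corollary}\label{cor:W}
Let $\mathfrak{g}$ be a simple Lie algebra, let $f\in\mathfrak{g}$ be an even nilpotent element, and let $k\neq-h^\vee$. Then Theorems \ref{thm:main}, \ref{thm:ribbon}, and \ref{thm:ind} hold for the simple affine $W$-algebra $\mcl{W}_k(\mathfrak{g},f)$ with its Dynkin conformal vector. In particular, they hold for all simple principal $W$-algebras at non-critical levels.
\end{corollary}

\begin{proof}
The universal $W$-algebra is freely generated by finitely many vectors of positive weight, and these weights are integers when $f$ is even \cite{KW}. So its simple quotient satisfies (V1) and (V3). This quotient is self-contragredient for the Dynkin conformal vector \cite{AvE,McR1}.
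\end{proof}

\begin{example}\label{ex:counter}
Condition (V2) cannot be omitted. Extend the Virasoro algebra by elements $J_n$ with $[L_m,J_n]=(m-n)J_{m+n}$ and $[J_m,J_n]=0$. Its vacuum module $V$ is freely generated by two vectors of weight $2$, and it is graded by the number of factors $J_n$.

The part $I$ of positive degree is a submodule of the $C_1$-cofinite module $V$. If $I_1$ is the part of degree one, then $C_1(I)\cap I_1=\sum_{n\geq2}L_{-n}I_1$. By the Poincar\'e--Birkhoff--Witt theorem, the vectors $J_{-n}\vac$ with $n\geq2$ are linearly independent modulo this space. So $\mcl{C}_0$ is not closed under submodules. By the proof of Theorem \ref{thm:ribbon}, it is not closed under contragredients either.
\end{example}

\end{document}
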